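\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\graph}{\operatorname{graph}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newtheorem{mainthm}{\sc Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Topological entropy and Floer theory in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the topological entropy of every smooth Reeb flow, on a closed contact manifold of any dimension, is the growth rate of a robust count of chords between two suitable Legendrians. Robust means that the count survives all subexponentially $C^0$-small changes of the contact form. The same holds for symplectomorphisms, Lagrangian intersections and Hofer's metric. Where Floer barcodes are defined, topological entropy is the maximum of the relative sequential barcode entropies. In particular, the entropy of any geodesic flow can be read off from the persistent homology of a space of paths with fixed endpoints. Formulas of this kind were known for surface maps and $3$-dimensional flows, where they rest on horseshoes. We assume neither hyperbolicity nor genericity.
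\end{abstract}

\maketitle

\section{Introduction and main results}

Floer theory produces orbits, and when it produces exponentially many of them it bounds the topological entropy from below, see e.g.\ \cite{MS,AP}. A basic question is whether this method is complete. Can all of the entropy of a given system be detected by holomorphic curves?

In the lowest dimensions it can. Meiwes \cite{Me1} approximated the entropy of a nonsingular flow on a closed $3$-manifold by the growth of orbits, or of chords, that are alone in their homotopy class in the complement of a link. For generic Reeb flows he deduced that contact homology in link complements recovers the entropy. \c{C}ineli, Ginzburg and G\"urel \cite{CGG1} counted instead the long bars in Floer barcodes. Their barcode entropy is at most the topological entropy and at least the entropy of any locally maximal hyperbolic set, and on surfaces the two entropies agree. Versions for geodesic flows, Reeb flows and Lagrangian boundary conditions are in \cite{GGM,FLS,CGG3,Fe1,Fe2,Me2}. We refer to \cite{CGGM} for a recent survey.

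All these equalities come from Katok's horseshoe theorem \cite{Ka} and its versions for flows. In higher dimensions a measure of positive entropy can have vanishing Lyapunov exponents, and horseshoes need not exist. Indeed, \c{C}ineli \cite{Ci} constructed Hamiltonian diffeomorphisms in dimension six and higher with positive topological entropy and zero barcode entropy. To our knowledge, no Floer-theoretic formula for topological entropy has been available beyond surface maps and $3$-dimensional flows.

In this article we prove such formulas in every dimension, for Reeb flows (Theorems \ref{t:reeb} and \ref{t:wrapped}), geodesic flows (Theorem \ref{t:geod}) and symplectomorphisms (Theorem \ref{t:symp}). They are derived from a substitute for the horseshoe theorem that allows zero exponents (Theorem \ref{t:main}).

All manifolds and maps are $C^\infty$. We will count objects of length at most $T$ that are robust at a scale $\epsilon$. If $a_\epsilon(T)$ is such a count, non-increasing in $\epsilon$, with $T$ real or an integer, we put
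\[
\Gr(a):=\lim_{\eta\searrow0}\ \limsup_{T\to\infty}\frac1T\log^+a_{e^{-\eta T}}(T).
\]
By a diagonal argument, $\Gr(a)$ is the supremum of the exponential growth rates of $a_{\epsilon_T}(T)$ over all thresholds with $\frac1T\log\epsilon_T\to0$. This is how \emph{sequential} barcode entropy is defined in \cite{CGG2}.

\subsection{Growth of robust chords}
Let $\alpha$ be a contact form on a closed connected manifold $Y$ of dimension at least $3$, with Reeb flow $\varphi_\alpha$. Put $d_{C^0}(\alpha,f\alpha)=\max|\log f|$. Let $\Lambda_0,\Lambda_1$ be disjoint closed Legendrian submanifolds. A \emph{chord} is an orbit segment from $\Lambda_0$ to $\Lambda_1$. It is \emph{non-degenerate} if the linearized flow takes $T\Lambda_0$ to a complement of $T\Lambda_1$ in $\xi=\ker\alpha$.

Consider all $\beta=f\alpha$ with $d_{C^0}(\alpha,\beta)<\epsilon$ whose chords of length at most $T$ are non-degenerate. Let $N_\epsilon(T)$ be the smallest number of such chords that any of these forms has, and set
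\[
\mathrm H(\alpha;\Lambda_0,\Lambda_1):=\Gr(N).
\]

\begin{mainthm}\label{t:reeb}
For every pair of disjoint closed Legendrians,
\[
\mathrm H(\alpha;\Lambda_0,\Lambda_1)\le\htop(\varphi_\alpha).
\]
Every such pair is isotopic, through pairs of disjoint Legendrians, to one for which equality holds.
\end{mainthm}

Every contact manifold contains small Legendrian spheres, so $\htop(\varphi_\alpha)$ is always the maximum of $\mathrm H$. The contact structure need not be tight or fillable.

\subsection{Applications to barcodes}
Suppose that $Y$ bounds a Liouville domain. Its completion $\widehat W$ contains $(0,\infty)\times Y$, where the Liouville form is $r\alpha$. By a \emph{filling} of a Legendrian we mean a properly embedded Lagrangian in $\widehat W$ that equals the cone over it on $\{r\ge1/4\}$, and on which the Liouville form has a primitive vanishing there. Having a filling is invariant under Legendrian isotopy.

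Given fillings $L_0,L_1$ of $\Lambda_0,\Lambda_1$, the Floer homologies $HW^T$ over $\F_2$ of Hamiltonians of slope $T$ form the wrapped Floer persistence module. Let $b_\epsilon(T)$ be the number of its bars that are longer than $\epsilon$ and begin at or before $T$. Put $\hat\hbar(\alpha;L_0,L_1):=\Gr(b)$.

\begin{mainthm}\label{t:wrapped}
We always have $\hat\hbar(\alpha;L_0,L_1)\le\htop(\varphi_\alpha)$. The isotopic pair in Theorem \ref{t:reeb} can be chosen so that equality holds for all of its fillings.
\end{mainthm}

For geodesic flows one can use cotangent fibres, and the result is a statement in classical Morse theory. Let $Q$ be a closed connected Riemannian manifold of dimension at least $2$, and let $\Omega^T_{p,q}$ be the space of paths from $p$ to $q$ of length at most $T$. Define $\hat\hbar(p,q)$ as above from the barcode of $T\mapsto H_*(\Omega^T_{p,q};\F_2)$.

\begin{mainthm}\label{t:geod}
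The topological entropy of the geodesic flow of $Q$ equals $\max_{p\ne q}\hat\hbar(p,q)$.
\end{mainthm}

\begin{rem}
The classical bounds for the entropy in terms of the homology of the loop space use only the infinite bars, see \cite{Pa}. Theorem \ref{t:geod} shows that the finite bars supply exactly what is missing. It may also be compared with Ma\~n\'e's formula \cite{Ma}, which counts all geodesics from $p$ to $q$ and averages over $p$ and $q$.
\end{rem}

Now let $\varphi$ be a symplectomorphism of a closed connected symplectic manifold $M$. For a Hamiltonian diffeomorphism $g$, let $\|g\|$ be the infimum of $\int_0^1\max|F_t|\,dt$ over the Hamiltonians $F$ generating $g$. For closed Lagrangians $L,L'$ put
\[
N_\epsilon(L,L'):=\min\{\#(gL\cap L')\mid \|g\|<\epsilon,\ gL\pitchfork L'\}.
\]
Let $\mathrm H(\varphi;L_0,L_1)$ be the growth rate $\Gr$ of $N_\epsilon(\varphi^nL_0,L_1)$.

We speak of the \emph{monotone case} if $\varphi$ is Hamiltonian and $L_0,L_1$ are monotone, Hamiltonian isotopic, and of minimal Maslov number at least $2$. Then the number $b_\epsilon(\varphi^nL_0,L_1)$ of Floer bars longer than $\epsilon$ is defined \cite{CGG1}. Its growth rate $\Gr$ is the relative sequential barcode entropy $\hat\hbar(\varphi;L_0,L_1)$.

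\begin{mainthm}\label{t:symp}
For all closed Lagrangians $L_0,L_1$ we have $\mathrm H(\varphi;L_0,L_1)\le\htop(\varphi)$, and in the monotone case $\hat\hbar(\varphi;L_0,L_1)\le\htop(\varphi)$. After moving $L_0$ and $L_1$ by suitable Hamiltonian isotopies, these become equalities. If both Lagrangians meet the support of an ergodic measure of maximal entropy, the isotopies can be taken arbitrarily $C^\infty$-small.
\end{mainthm}

For a Hamiltonian diffeomorphism $\psi$ of a monotone manifold, write $b_\epsilon(\psi)=b_\epsilon(\graph\psi,\Delta)$, with $\Delta$ the diagonal. This counts the bars in the Floer barcode of $\psi$. The next corollary says that the entropy missed by the barcodes of the iterates reappears after one arbitrarily small twist.

\begin{cor}\label{c:twist}
Let $M$ be monotone and $\varphi$ Hamiltonian. For every Hamiltonian diffeomorphism $g$, the growth rate $\Gr$ of $b_\epsilon(\varphi^n\circ g)$ is at most $\htop(\varphi)$. Equality holds for some $g$ arbitrarily $C^\infty$-close to the identity.
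\end{cor}

\begin{cor}\label{c:rigid}
Let $\varphi$ be a Hamiltonian diffeomorphism of any closed connected symplectic manifold. If $\|\varphi^n\|\le e^{-\gamma n}$ for some $\gamma>0$ and infinitely many $n$, then $\htop(\varphi)=0$.
\end{cor}

\begin{rem}
The upper bounds in Theorems \ref{t:reeb}--\ref{t:symp} follow from the argument of \cite{CGG1,CGG2}, see also \cite{Fe1}. What is new is that they are attained. The optimal boundary conditions depend on the system, and the threshold $\epsilon$ shrinks subexponentially. We do not claim that $\epsilon$ can be kept fixed. In particular, our results do not imply semicontinuity statements such as those of \cite{ADMP} in dimension $3$.
\end{rem}

\subsection{Regular chords}\label{s:regular}
Let $(X,\omega)$ be a symplectic manifold of dimension $2d$ with a compatible metric, and let $\varphi$ be a compactly supported symplectomorphism of $X$. Write $x_i=\varphi^i(x)$. Lagrangians are properly embedded. A \emph{compact family} of Lagrangians is one parametrized by a compact space, continuously in the $C^\infty$ topology on compact sets. A \emph{chord of length $n$} of a pair $(L_0,L_1)$ is a point $x\in L_0\cap\varphi^{-n}L_1$.

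Given $x\in X$ and Lagrangian planes $P\subset T_{x_0}X$ and $P'\subset T_{x_n}X$, consider the operator
\[
\cD(v_0,\dots,v_n)=(v_i-D\varphi\,v_{i-1})_{i=1}^n,\qquad v_i\in T_{x_i}X,\quad v_0\in P,\quad v_n\in P'.
\]
Its domain and target have the same dimension, and we give both the maximum norm. Put $\Gamma_n(x;P,P')=\|\cD^{-1}\|$, which is infinite unless $D\varphi^n(P)$ is transverse to $P'$. A chord $x$ is \emph{$\kappa$-regular} if $\Gamma_n(x;T_{x_0}L_0,T_{x_n}L_1)<\kappa$.

Let $\hat P$ denote a unit $d$-vector spanning $P$. For a linear symplectic map $A$ put
\[
\Phi(A)=\|\wedge^dA\|,\qquad w(A;P,P')=|A\hat P\wedge\hat P'|.
\]
Let $\mu$ be an ergodic $\varphi$-invariant probability measure, and let $U_0,U_1$ be open sets of positive measure. We call two compact families $\cL_0,\cL_1$ \emph{ample on $(U_0,U_1)$} if there is $c>0$ with the following property. For all $n\ge1$, every $x\in\supp\mu\cap U_0\cap\varphi^{-n}U_1$ is a chord of some pair $(L_0,L_1)\in\cL_0\times\cL_1$ with
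\begin{equation}\label{e:ample}
w(D\varphi^n(x);T_{x_0}L_0,T_{x_n}L_1)\ge c\,\Phi(D\varphi^n(x)).
\end{equation}

\begin{mainthm}\label{t:main}
Let $\cL_0,\cL_1$ be ample on $(U_0,U_1)$, and let $\eta>0$. For infinitely many $n$ there is a pair $(L_0,L_1)\in\cL_0\times\cL_1$ such that
\begin{enumerate}
\item $L_0$ and $L_1$ both meet $\supp\mu$;
\item the pair has at least $e^{(h_\mu(\varphi)-\eta)n}$ chords of length $n$ that are $e^{\eta n}$-regular and whose orbit segments stay at distance less than $\eta$ from $\supp\mu$.
\end{enumerate}
If $U_0=U_1=X$, this holds for all large $n$.
\end{mainthm}

Here is the strategy. A horseshoe bounds $\Gamma_n$ uniformly, through a splitting into stable and unstable directions. We use no splitting. Cramer's rule bounds $\Gamma_n$ by the failure of $\Phi$ to be multiplicative along the orbit, and by Kingman's theorem this failure is subexponential for every ergodic measure. Newton's method then closes up orbit segments whose ends are subexponentially close to $L_0$ and $L_1$. At that precision there are only subexponentially many possible positions for the ends, so one pair of Lagrangians catches almost all of the entropy. A Baire argument makes the pair independent of $n$. Finally, a holomorphic strip needs area at least $c\kappa^{-8}$ to leave a $\kappa$-regular chord.

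Several ingredients are borrowed. Counting separated orbit segments with prescribed ends is Katok's method \cite{Ka}. Bounding Green's functions by Cramer's rule and Lyapunov exponents is familiar for Schr\"odinger operators, see e.g.\ \cite{BG}. The area bound is a quantitative form of the crossing energy argument of \cite{GG,CGG1}. Floer theory below the bubbling threshold is due to Chekanov \cite{Ch}.

\textbf{Organization of the paper:} Section \ref{s:prelim} collects the results that we quote. Section \ref{s:construction} proves Theorem \ref{t:main} and fixes the boundary conditions. Section \ref{s:strips} treats holomorphic strips, and Section \ref{s:proofs} deduces Theorems \ref{t:reeb}--\ref{t:symp} and the corollaries.

\section{Preliminaries: entropy and barcodes}\label{s:prelim}

\subsection{Entropy and volume}
We use the following results.
\begin{itemize}
\item[(E1)] \cite{Ne} A smooth diffeomorphism $f$ of a closed manifold has an ergodic measure of maximal entropy.
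\item[(E2)] \cite{Yo} For such $f$ and a compact immersed submanifold $\Sigma$, possibly with boundary, $\limsup\frac1n\log\vol(f^n\Sigma)\le\htop(f)$.
\item[(E3)] \cite[Theorem 1.1]{Ka} Let $\mu$ be ergodic for a homeomorphism of a compact metric space, and let $\eta,c>0$. There is $\varepsilon>0$ such that, for all large $n$, every Borel set of measure at least $c$ contains an $(n,\varepsilon)$-separated set with at least $e^{(h_\mu-\eta)n}$ points.
\item[(E4)] (Crofton's inequality, \cite[\S5]{CGG1}.) Let $L$ be a closed submanifold and $g_s$, $s\in B$, a smooth family of diffeomorphisms over a closed ball $B\subset\R^m$. Assume that $(s,x)\mapsto g_s(x)$ is a submersion on $B\times L$. There is $C$ such that every compact immersed $\Sigma$ of complementary dimension is transverse to $g_sL$ for almost every $s$, and
\[
\int_B\#(\Sigma\cap g_sL)\,ds\le C\vol(\Sigma).
\]
\end{itemize}

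\subsection{Barcodes}
In the monotone case the Floer complex is taken over the universal Novikov field and is generated by all intersection points. We need two properties from \cite[\S3]{CGG1}.
\begin{itemize}
\item[(B1)] If $\|g\|<\delta$, then $b_{\epsilon+4\delta}(L,L')\le b_\epsilon(gL,L')$. If $L\pitchfork L'$, then $b_\epsilon(L,L')\le\#(L\cap L')$. Hence $b_{5\epsilon}\le N_\epsilon$.
\item[(B2)] Let $L\pitchfork L'$. Call a generator \emph{$\epsilon$-isolated} if every non-constant holomorphic strip with an end at it has area greater than $\epsilon$. If $p$ generators are $\epsilon$-isolated, then $b_\epsilon(L,L')\ge p/2$.
\end{itemize}
For wrapped Floer homology we use the following standard facts. See \cite{Fe1}, and \cite{FLS,CGG3} for the closed orbit versions.
\begin{itemize}
\item[(W1)] If $d_{C^0}(\alpha,\beta)<\epsilon$, the modules of $\alpha$ and $\beta$ are interleaved by $T\mapsto e^\epsilon T$. If the chords of $\beta$ of length at most $T$ are non-degenerate, then the number of its bars beginning at or before $T$ exceeds the number of these chords by at most a constant $C_0$, which depends only on $L_0,L_1$.
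\item[(W2)] There is $\tau_0$, depending only on $L_0,L_1$, with the following property. Let $\psi(r)$ vanish for $r\le1/2$, satisfy $\psi''>0$ on $(1/2,2)$, and have constant slope $\sigma$ for $r\ge2$, where $\sigma$ is not the length of a chord. Put $\psi^*(\tau)=\max_r(\tau r-\psi(r))$, so that $1/2\le(\psi^*)'\le2$. For $\tau_0\le\tau\le\sigma$, the Floer homology of $(L_0,L_1;\psi)$ in action at most $\psi^*(\tau)$ is isomorphic to $HW^\tau$, compatibly with the persistence maps. A Reeb chord of length $\tau$ gives a generator of action $\psi^*(\tau)$.
\item[(W3)] \cite{AS} For the fibres $T_p^*Q$ and $T_q^*Q$, the module $HW^T$ is isomorphic to $H_*(\Omega^T_{p,q};\F_2)$.
\end{itemize}
By (W1) and the stability theorem for barcodes,
\begin{equation}\label{e:bN}
b_{3\epsilon T}(T)\le C_0+N_\epsilon(T+1)\qquad\text{if $T\ge1$ and $\epsilon T$ is small.}
\end{equation}
In the exact case we also need a version of (B2) that remembers the action.

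\begin{lem}\label{l:window}
Consider a finite complex over $\F_2$ filtered by the actions of its generators. Suppose that $p$ generators occur in no non-zero entry of the differential with action drop at most $\epsilon$. Then there are at least $p/2$ bars longer than $\epsilon/3$, each with an endpoint within $\epsilon/3$ of the action of one of these generators.
\end{lem}

\begin{proof}
Let $\delta=\epsilon/3$ and $A\in\delta\mathbb Z$. Consider the subquotient complexes for the action windows $(A-\delta,A+\delta]$ and $(A,A+2\delta]$. The given generators with action in $(A,A+\delta]$ span a direct summand with zero differential in both. So their number is at most the rank of the natural map between the two homologies. This rank is the number of endpoints of bars in $(A,A+\delta]$ whose other endpoint lies outside $(A-\delta,A+2\delta]$. Sum over the $A$ for which such a generator exists. Each bar is counted at most twice.
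\end{proof}

\section{Construction of regular chords}\label{s:construction}

We work in the setting of Section \ref{s:regular}.

\subsection{The linearized problem}
The singular values of a linear symplectic map $A$ come in pairs $\sigma,\sigma^{-1}$. Therefore
\[
\Phi(A)\ge1,\qquad \Phi(A^{-1})=\Phi(A),\qquad \|\wedge^kA\|\le\Phi(A)\ \text{ for all }k.
\]
Also, $\Phi$ is submultiplicative. For $0\le i\le j\le n$ write $A_{j,i}=D\varphi^{j-i}(x_i)$, and put
\[
B_n(x):=\max_{0\le i\le j\le n}\frac{\Phi(A_{i,0})\,\Phi(A_{j,i})\,\Phi(A_{n,j})}{\Phi(A_{n,0})}.
\]

\begin{lem}\label{l:green}
If $w(A_{n,0};P,P')\ge c\,\Phi(A_{n,0})$ with $c>0$, then $\Gamma_n(x;P,P')\le nB_n(x)/c$.
\end{lem}

\begin{proof}
Put $\pi_i=A_{i,0}\hat P$ and $\pi_i'=A_{n,i}^{-1}\hat P'$. Since $D\varphi$ preserves volume, $|\pi_i\wedge\pi'_i|$ equals $w:=w(A_{n,0};P,P')$ for every $i$. As $w>0$, the operator $\cD$ is invertible. By linearity it suffices to show that $\|v\|\le B_n(x)|e|/c$ whenever $\cD v$ has a single non-zero entry $e$, say at index $j$.

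In that case $v_i\wedge\pi_i=0$ for $i<j$, and $v_i\wedge\pi'_i=0$ for $i\ge j$. Moreover $A_{j,i}v_i=v_j-e$ for $i<j$.

Let $i<j$ and let $\lambda$ be a unit covector at $x_i$. Contracting $v_i\wedge\pi_i=0$ with $\lambda$ gives $\lambda(v_i)\pi_i=v_i\wedge\iota_\lambda\pi_i$. Apply $A_{j,i}$ and take the wedge product with $\pi'_j$. Since $v_j\wedge\pi_j'=0$, we get
\[
\lambda(v_i)\,\pi_j\wedge\pi'_j=-\,e\wedge A_{j,i}(\iota_\lambda\pi_i)\wedge\pi'_j .
\]
All factors are decomposable, so
\[
|\lambda(v_i)|\,w\le|e|\,\Phi(A_{j,i})\,\Phi(A_{i,0})\,\Phi(A_{n,j})\le|e|\,B_n(x)\,\Phi(A_{n,0}).
\]

For $i\ge j$, contract $v_i\wedge\pi'_i=0$ with $\lambda$, apply $A_{i,j}^{-1}$, and take the wedge product with $\pi_j$. Now $(v_j-e)\wedge\pi_j=0$, and in the same way
\[
|\lambda(v_i)|\,w\le|e|\,\Phi(A_{i,j})\,\Phi(A_{n,i})\,\Phi(A_{j,0})\le|e|\,B_n(x)\,\Phi(A_{n,0}).\qedhere
\]
\end{proof}

\begin{lem}\label{l:kingman}
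If $\mu$ is ergodic, then $\frac1n\log B_n(x)\to0$ for $\mu$-almost every $x$.
\end{lem}

\begin{proof}
Let $f_m=\frac1m\log\Phi(D\varphi^m)\ge0$ and $C=\max f_1$. By Kingman's theorem, $\frac1n\log\Phi(A_{n,0})$ converges almost everywhere to $\chi=\lim_m\int f_m\,d\mu$.

Fix $m$. Cut $[i,j]$ into blocks of length $m$ and two end pieces of length less than $m$. Averaging over the $m$ possible offsets gives
\[
\log\Phi(A_{j,i})\le2mC+\sum_{t=i}^{j-1}f_m(x_t).
\]
So the logarithm of the numerator in $B_n(x)$ is at most $6mC+\sum_{t=0}^{n-1}f_m(x_t)$. By Birkhoff's theorem, $\limsup\frac1n\log B_n\le\int f_m\,d\mu-\chi$ almost everywhere. Let $m\to\infty$, and note that $B_n\ge1$.
\end{proof}

\subsection{A closing lemma}
Distances between planes are measured in the Grassmann bundle, so they include the distance between the base points.

\begin{lem}\label{l:closing}
Let $\cL_0,\cL_1$ be compact families and $X_0$ a compact $\varphi$-invariant set. There are $c,C>0$ such that the following holds for all $n\ge1$, $\kappa\ge1$, $x\in X_0$ and $L_i\in\cL_i$.
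\begin{enumerate}
\item Suppose that $\Gamma_n(x;P,P')\le\kappa$, and that $L_0$ and $L_1$ have tangent planes within $\delta\le c\kappa^{-2}$ of $P$ and $P'$. Then $(L_0,L_1)$ has a $C\kappa$-regular chord $y$ of length $n$ with $\max_id(x_i,y_i)\le C\kappa\delta$.
\item Suppose that $x$ is a $\kappa$-regular chord of length $n$. If $z_0\in L_0$, $z_n\in L_1$ and $\max_{0\le i\le n}d(z_i,x_i)\le c/\kappa$, then
\[
\max_id(z_i,x_i)\le C\kappa\max_id(z_i,\varphi(z_{i-1})).
\]
\end{enumerate}
\end{lem}

\begin{proof}
In normal coordinates at $x_0$, the Lagrangian $L_0$ is locally the graph of a map $\gamma_0:P\to P^\perp$. This map is uniformly $C^2$-bounded, and its $1$-jet at $0$ is $O(\delta)$. Define $\gamma_1$ for $L_1$ at $x_n$ in the same way. For small $v$ in the domain of $\cD$ put
\[
z_0=\exp_{x_0}(v_0+\gamma_0(v_0)),\qquad z_n=\exp_{x_n}(v_n+\gamma_1(v_n)),
\]
and $z_i=\exp_{x_i}v_i$ for $0<i<n$. Let
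\[
\Psi(v)=\big(\exp_{x_i}^{-1}z_i-\exp_{x_i}^{-1}\varphi(z_{i-1})\big)_{i=1}^n.
\]
The zeros of $\Psi$ are chords. Each entry of $\Psi$ depends on only two entries of $v$. So there is a large constant $C_1$, independent of $n$, such that
\[
\|\Psi(0)\|\le C_1\delta,\qquad\|D\Psi(v)-\cD\|\le C_1(\delta+\|v\|)\quad\text{for }\|v\|\le1/C_1.
\]

Put $r=(4C_1\kappa)^{-1}$ and assume $\delta\le(8C_1^2\kappa^2)^{-1}$. The map $v\mapsto v-\cD^{-1}\Psi(v)$ is $\frac12$-Lipschitz on the ball of radius $r$, and it moves $0$ by at most $C_1\kappa\delta\le r/2$. Hence it has a fixed point $v$ with $\|v\|\le2C_1\kappa\delta$, and there $\|D\Psi(v)^{-1}\|\le2\kappa$. Up to uniformly bounded changes of coordinates, $D\Psi(v)$ is the operator $\cD$ of the corresponding chord. This proves (1).

In (2) we have $\delta=0$, and the same Lipschitz bound gives $\|v\|\le2\kappa\|\Psi(v)\|$ on the ball of radius $r$.
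\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
Let $\theta>0$ be small and $m_0=\mu(U_0)\mu(U_1)$. By ergodicity, $\mu(U_0\cap\varphi^{-n}U_1)\ge m_0/2$ for infinitely many $n$. If $U_0=U_1=X$, this holds for all $n$. Let $n$ be such a time, and assume it is large.

By Lemma \ref{l:kingman}, the points $x\in\supp\mu\cap U_0\cap\varphi^{-n}U_1$ with $B_n(x)\le e^{\theta n}$ have measure at least $m_0/4$. By (E3) they contain an $(n,\varepsilon)$-separated set $S$ with $\#S\ge e^{(h_\mu-\theta)n}$, where $\varepsilon$ does not depend on $n$. For each $x\in S$ choose a pair of Lagrangians satisfying \eqref{e:ample}, and let $P_x,P'_x$ be its tangent planes at $x_0,x_n$. By Lemma \ref{l:green},
\[
\Gamma_n(x;P_x,P'_x)\le\kappa:=e^{2\theta n}.
\]

Put $\delta=e^{-5\theta n}$. The pairs $(P_x,P'_x)$ lie in a fixed compact subset of a manifold, of dimension $D$ say. So there are $x^*\in S$ and $S'\subset S$ with $\#S'\ge C^{-1}\delta^D\#S$ such that $(P_x,P'_x)$ is within $\delta$ of $(P_{x^*},P'_{x^*})$ for all $x\in S'$. Let $(L_0,L_1)$ be the pair chosen for $x^*$. It satisfies (1), since $x^*\in L_0$ and $\varphi^n(x^*)\in L_1$.

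For large $n$, Lemma \ref{l:closing}(1) applies to every $x\in S'$. It gives a $Ce^{2\theta n}$-regular chord of $(L_0,L_1)$ whose orbit segment is within $Ce^{-3\theta n}$ of that of $x$. These chords are distinct because $S'$ is $(n,\varepsilon)$-separated. Their number is at least $C^{-1}e^{(h_\mu-(5D+1)\theta)n}$. Taking $\theta$ small in terms of $\eta$ proves (2). \qed

\subsection{Fixing the boundary conditions}
Call a set $\mathcal P$ of Lagrangian planes in a Hermitian vector space \emph{$c$-complete} if for every Lagrangian plane $E$ some $P\in\mathcal P$ has $|\hat P\wedge\hat E|\ge c$.

\begin{lem}\label{l:complete}
Let $A$ be a linear symplectic map, and let $\mathcal P,\mathcal P'$ be $c$-complete sets in its domain and target. Then $w(A;P,P')\ge c^2\Phi(A)$ for some $P\in\mathcal P$ and $P'\in\mathcal P'$.
\end{lem}

\begin{proof}
The positive symplectic map $(A^*A)^{1/2}$ has an invariant Lagrangian plane $E$ carrying its $d$ largest eigenvalues, and $E^\perp$ is Lagrangian too. For every $P$,
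\[
|A\hat P|\ge\Phi(A)\,|\langle\hat P,\hat E\rangle|=\Phi(A)\,|\hat P\wedge\widehat{E^\perp}|.
\]
Choose $P$ by applying completeness to $E^\perp$, and then $P'$ by applying it to $A(P)$.
\end{proof}

Reeb flows enter our setting through the symplectization $X=(0,\infty)\times Y$ with $\omega=d(r\alpha)$. A \emph{profile} is a smooth function $\zeta(r)$ such that
\begin{itemize}
\item $\zeta=0$ for $r\le1/2$, and $\zeta'=0$ for $r\ge3$;
\item $\zeta''>0$ on $(1/2,2)$, $\zeta''<0$ on $(2,3)$, and $\zeta''$ vanishes to infinite order at $2$;
\item $\zeta'(r)=r$ near $r=1$.
\end{itemize}
Its maximal slope $a=\zeta'(2)$ can be any number greater than $1$. The Hamiltonian $H=\zeta(r)$ has the vector field $\zeta'(r)R$, where $R$ is the Reeb field. We put $\varphi=\varphi_H^1$. On $\{r=1\}=Y$ this is the time-one map of the Reeb flow. We choose the metric so that, along $Y$, the vectors $\partial_r,R$ are orthonormal and orthogonal to $\xi$.

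Fix an ergodic measure $\mu$ for $\varphi$, supported in $Y$ in the Reeb case. Call a pair $(L_0,L_1)$ \emph{$k$-rich} if it satisfies conclusion (2) of Theorem \ref{t:main} with $\eta=1/k$ for some $n\ge k$. This is an open condition, since regular chords persist under small perturbations.

\begin{prop}\label{p:baire}
\begin{enumerate}
\item[(a)] Let $X$ be closed, and let $L_0,L_1$ meet $\supp\mu$. Then arbitrarily $C^\infty$-small Hamiltonian isotopies take them to a pair that is $k$-rich for all $k$.
\item[(b)] In the Reeb case, let $\Lambda_0,\Lambda_1$ meet $\supp\mu$. Then arbitrarily $C^\infty$-small Legendrian isotopies take them to a pair whose cones are $k$-rich for all $k$.
\item[(c)] For the geodesic flow of $Q$ there are points $p\ne q$ such that, for every $k$, the pair $(\varphi_H^sT_p^*Q,\varphi_H^tT_q^*Q)$ is $k$-rich for some $s,t\in[-1,2]$.
\end{enumerate}
\end{prop}

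\begin{proof}
(a) Using Weinstein neighbourhoods, represent Lagrangians near $L_i$ as graphs of $df_i$, with $f_i$ in an open neighbourhood of $0$ in $C^\infty(L_i)$. Let $\mathcal Z$ be the set of $(f_0,f_1)$ for which both graphs meet $\supp\mu$. It is a closed subset of an open subset of a Fr\'echet space, hence a Baire space, and it contains $(0,0)$. It suffices to show that the $k$-rich pairs are dense in $\mathcal Z$.

Take $(f_0,f_1)\in\mathcal Z$ and points $z_i\in\supp\mu$ on the two graphs. Add to $f_i$ a cut-off function times an arbitrary small polynomial of degree at most $2$ in local coordinates. This gives a compact family $\cL_i$, as close to the graph of $df_i$ as we like. The tangent planes of its members fill an open set of the Lagrangian Grassmann bundle that meets the fibre over $z_i$.

The planes transverse to a given Lagrangian plane are dense. So, by compactness, there are $c>0$ and neighbourhoods $U_i$ of $z_i$ over each point of which these tangent planes form a $c$-complete set. By Lemma \ref{l:complete} the families are ample on $(U_0,U_1)$. Theorem \ref{t:main} gives a $k$-rich pair in $\cL_0\times\cL_1$, and by its conclusion (1) this pair lies in $\mathcal Z$.

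(b) Argue in the same way with graphs of $1$-jets. We only have to check that the families of cones are ample. Along $Y$ we have the orthogonal splitting $D\varphi^n=S_n\oplus A$, where $A=D\varphi^n_\alpha|_\xi$ and
\[
S_n\partial_r=\partial_r+nR,\qquad S_nR=R.
\]
The tangent planes of cones have the form $\R\partial_r\oplus P$ with $P\subset\xi$ Lagrangian, and
\[
w(D\varphi^n;\R\partial_r\oplus P,\R\partial_r\oplus P')=n\,w(A;P,P'),\qquad\Phi(D\varphi^n)\le2n\,\Phi(A).
\]
So Lemma \ref{l:complete}, applied in $\xi$, gives \eqref{e:ample}.

(c) Here $Y$ is the unit cotangent bundle, and $H$ is the kinetic energy plus a constant near $Y$. Let $Q_\mu$ be the projection to $Q$ of the compact flow-invariant set $\bigcup_{0\le s\le1}\varphi_H^{-s}(\supp\mu)$. The set $\mathcal Z$ of pairs of distinct points of $Q_\mu$ is non-empty and locally compact, hence a Baire space. For each $k$, the pairs that satisfy the conclusion form an open subset. We show that it is dense.

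Let $(p,q)\in\mathcal Z$. Choose $z_0\in\supp\mu$ and $s_0\in[0,1]$ with $\varphi_H^{-s_0}z_0\in T_p^*Q$. Let $\cL_0$ consist of the Lagrangians $\varphi_H^sT^*_{p'}Q$, with $p'$ in a small closed ball around $p$ and $s$ in a much smaller closed interval around $s_0$. For $x\in Y$ near $z_0$ and each such $s$, one member passes through $x$. Its tangent plane there is the image under $D\varphi_H^s$ of the vertical plane at $\varphi_H^{-s}x$.

By the twist property of the vertical bundle \cite[Chapter 2]{Pa}, this plane is transverse to any given Lagrangian plane except at isolated values of $s$. By compactness, these planes form a $c$-complete set for all $x\in Y$ near $z_0$, with a uniform $c>0$. Define $\cL_1$ from $q$ in the same way. The two families are ample by Lemma \ref{l:complete}, and Theorem \ref{t:main} gives a $k$-rich pair. Its base points lie in $Q_\mu$, by conclusion (1).
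\end{proof}

\begin{rem}\label{r:profile}
Any two profiles have the same derivative near $r=1$, and the chords in (b) and (c) approach $\{r=1\}$ as $k\to\infty$. So, for large $k$, the same chords serve for any other given profile.
\end{rem}

\section{Holomorphic strips at regular chords}\label{s:strips}

Let $X_0\subset X$ be a compact set whose interior contains the support of $\varphi$. If $X$ is closed, we take $X_0=X$. Let $\cL_0,\cL_1$ be compact families such that $L_0\cap L_1$ lies in the interior of $X_0$ for all $L_i\in\cL_i$. Choose compatible almost complex structures $J_t$, $t\in\R$, which are independent of $t$ outside $X_0$ and satisfy $J_{t+1}=\varphi^*J_t$.

A \emph{strip of width $n$} is a solution $u:\R\times[0,n]\to X$ of
\[
\partial_su+J_t\partial_tu=0,\qquad u(s,0)\in L_0,\qquad u(s,n)\in\varphi^{-n}L_1,
\]
which converges to chords as $s\to\pm\infty$.

Fix a compact neighbourhood $X_1$ of $X_0$. There is $a_0>0$, independent of $n$, with two properties.
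\begin{itemize}
\item Solutions of energy less than $a_0$ stay in $X_1$. This follows from the monotonicity lemma in $X_1\setminus X_0$, where the data do not depend on $t$ or $n$.
\item Every non-constant sphere or disc that can bubble off in $X_1$ has area at least $a_0$. Indeed, a power of $\varphi$ turns it into a $J_t$-holomorphic sphere with $t\in[0,1]$, or into a $J_0$-holomorphic disc on $L_0$ or $L_1$.
\end{itemize}
Both properties persist if a Hamiltonian term supported in $X_0$ is added to the equation. Below this threshold the usual compactness, transversality and gluing results of Floer theory therefore apply, without any topological hypothesis, see \cite{Ch,McS}.

\begin{lem}\label{l:energy}
There is $c>0$ such that, for all $n\ge1$, $\kappa\ge1$ and $L_i\in\cL_i$, every non-constant strip of width $n$ with an end at a $\kappa$-regular chord has area greater than $c\kappa^{-8}$. The same $c$ works after sufficiently $C^\infty$-small perturbations, inside $X_0$, of $L_0$ and of $(J_t)_{t\in[0,n]}$.
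\end{lem}

\begin{proof}
Let $u$ be a strip of area $E<a_0$ with an end at the $\kappa$-regular chord $x$. For $0\le i\le n$ put $u_i(s,t)=\varphi^i(u(s,t+i))$. These maps solve the same differential equation as $u$. For $|t|\le2$, their almost complex structures and boundary conditions range over a compact family that does not depend on $i$ or $n$.

No bubble can form, so the rescaling argument bounds $|du_i|$ there. Elliptic regularity then bounds the second derivatives for $|t|\le3/2$, uniformly in $u$, $i$ and $n$ \cite[Chapter 4]{McS}. If $|du_i|=m$ at a point with $0\le t\le1$, it follows that $|du_i|\ge m/2$ on a half-disc of radius comparable to $m$. Hence
\begin{equation}\label{e:pointwise}
|du_i|\le CE^{1/4}\quad\text{on }\R\times[0,1],\qquad0\le i<n.
\end{equation}

Put $z_i(s)=u_i(s,0)$. Then $z_0(s)\in L_0$, $z_n(s)\in L_1$ and $z_{i+1}(s)=\varphi(u_i(s,1))$. By \eqref{e:pointwise},
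\[
d(z_{i+1}(s),\varphi(z_i(s)))\le CE^{1/4}\quad\text{for all }s.
\]
Let $D(s)=\max_id(z_i(s),x_i)$, and let $c_1$ be the constant $c$ of Lemma \ref{l:closing}. By part (2) of that lemma, $D(s)\le c_1/\kappa$ implies $D(s)\le C\kappa E^{1/4}$.

Suppose that $E\le c\kappa^{-8}$, with $c$ so small that $C\kappa E^{1/4}<c_1/\kappa$. The function $D$ is continuous and tends to $0$ at one end. Therefore $D(s)\le C\kappa E^{1/4}$ for all $s$. By Lemma \ref{l:closing}(2) again, the chord at the other end is also $x$.

So each $u_i(\R\times[0,1])$ lies in a small ball around $x_i$, and each $z_i$ is a small loop based at $x_i$. Let $\mathcal A(z)$ be the symplectic area of a small disc bounded by a small loop $z$. This quantity is invariant under $\varphi$. By Stokes' theorem, $u_i|_{\R\times[0,1]}$ has area
\[
\mathcal A(z_i)-\mathcal A(\varphi^{-1}z_{i+1})=\mathcal A(z_i)-\mathcal A(z_{i+1}).
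\]
Summing gives $E=\mathcal A(z_0)-\mathcal A(z_n)$. This vanishes because $z_0$ and $z_n$ are small loops in Lagrangians. Thus $u$ is constant.

The constants depend only on bounds for finitely many derivatives of the data, which gives the last assertion.
\end{proof}

\begin{prop}\label{p:persist}
There is $c>0$ with the following property. Suppose that $(L_0,L_1)\in\cL_0\times\cL_1$ has $p$ chords of length $n$ that are $\kappa$-regular, where $\kappa\ge1$. Let $g$ be generated by a Hamiltonian $F$ supported in the interior of $X_0$, with $\int\max|F_t|\,dt<c\kappa^{-8}$. If $\varphi^ngL_0\pitchfork L_1$, then $\#(\varphi^ngL_0\cap L_1)\ge p$.
\end{prop}

\begin{proof}
Put $\delta=c\kappa^{-8}$, with $c$ so small that $2\delta$ is less than both $a_0$ and the bound in Lemma \ref{l:energy}. We may assume that $L_0\pitchfork\varphi^{-n}L_1$. To arrange this, make a very small Hamiltonian perturbation of $L_0$ and absorb its inverse into $g$; the $p$ chords persist and stay $\kappa$-regular.

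Let $S$ be the set of these chords. Reparametrize $F$ over $[0,n]$, and let $S'$ be the set of its trajectories from $L_0$ to $\varphi^{-n}L_1$. Then $\#S'=\#(\varphi^ngL_0\cap L_1)$.

Consider the equation
\[
\partial_su+J_{s,t}\big(\partial_tu-\rho(s)X_{F_t}\big)=0
\]
with the boundary conditions of a strip. Here $J_{s,t}$ is a generic small perturbation of $J_t$ inside $X_0$. Let $e(u)$ be the drop of the action along a solution. It is locally constant on moduli spaces and additive under breaking. The energy $E(u)\ge0$ satisfies
\[
|E(u)-e(u)|\le\delta\int|\rho'|.
\]

First let $\rho$ increase from $0$ to $1$. Then $e(u)\ge-\delta$, and solutions with $e(u)\le\delta$ have energy at most $2\delta$. Count modulo $2$ the finitely many rigid ones from $S$ to $S'$, with weights $\mathsf t^{e(u)}$, where $\mathsf t$ is a formal variable. This gives an $S'\times S$ matrix $\mathbf M$ over the ring of finite $\F_2$-combinations of real powers of $\mathsf t$. A decreasing $\rho$ gives an $S\times S'$ matrix $\mathbf M'$ in the same way.

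Now take a family $\rho_R$, $R\ge0$, of functions that rise and then fall. Let $\rho_0=0$, and let $\rho_R$ converge to the concatenation of the two previous functions as $R\to\infty$. Fix $x,x'\in S$ and $e\le0$. Consider the one-dimensional space of pairs $(R,u)$ where $u$ runs from $x$ to $x'$ and $e(u)=e$.

These solutions have energy at most $2\delta$, so nothing bubbles. By Lemma \ref{l:energy}, no non-constant strip breaks off at $x$ or $x'$. At $R=0$ there is one solution, the constant one, if $x=x'$ and $e=0$, and none otherwise. The ends at $R=\infty$ are counted by the coefficient of $\mathsf t^e$ in $(\mathbf M'\mathbf M)_{x'x}$. Here we use that both pieces have action drop at least $-\delta$, and hence at most $\delta$.

Therefore $\mathbf M'\mathbf M$ is the identity plus terms with positive exponents. Its determinant is non-zero, so $\mathbf M$ has rank $p$ over the field of fractions. Hence $\#S'\ge p$.
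\end{proof}

\section{Proofs of Theorems \ref{t:reeb}--\ref{t:symp}}\label{s:proofs}

\subsection{Upper bounds}\label{s:upper}
For Theorem \ref{t:symp}, choose Hamiltonians $F_1,\dots,F_m$ whose vector fields span $TM$. Let $g_s$ be the time-one map of $\sum s_jF_j$, so that $\|g_s\|\le C|s|$. Apply (E4) to $L_1$, and average over a ball of radius comparable to $\epsilon$. For small $\epsilon$ we obtain
\begin{equation}\label{e:upper}
N_\epsilon(\varphi^nL_0,L_1)\le C\epsilon^{-m}\vol(\varphi^nL_0).
\end{equation}
With $\epsilon=e^{-\eta n}$, the growth rate of the right-hand side is at most $m\eta+\htop(\varphi)$, by (E2). So $\mathrm H\le\htop$. In the monotone case $\hat\hbar\le\mathrm H$, by (B1).

For Reeb flows, let $g_s$ be generated by contact vector fields that span $TY$ along $\Lambda_1$ and vanish near $\Lambda_0$. The form $\beta_s=g_s^*\alpha$ satisfies $d_{C^0}(\alpha,\beta_s)\le C|s|$. Its chords of length at most $T$ correspond to the intersections of $g_s\Lambda_1$ with the immersion
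\[
\Sigma_T:\Lambda_0\times[0,T]\to Y,\qquad(x,t)\mapsto\varphi_\alpha^t(x).
\]
They are non-degenerate when these intersections are transverse. By (E4), $N_\epsilon(T)\le C\epsilon^{-m}\vol(\Sigma_T)$. Since $\vol(\Sigma_T)\le\sum_{j\le T}\vol(\varphi_\alpha^j\Sigma_1)$, (E2) gives $\mathrm H\le\htop$. Then \eqref{e:bN} gives the upper bound in Theorem \ref{t:wrapped}, and (W3) gives the one in Theorem \ref{t:geod}.

If the entropy vanishes, all four theorems are now proved. From here on, $h>0$ denotes the entropy, and $\mu$ is an ergodic measure of maximal entropy for $\varphi$, or for the time-one map of the Reeb flow. It exists by (E1), and it has no atoms.

\subsection{Symplectomorphisms}
\begin{proof}[Proof of Theorem \ref{t:symp}]
Move $L_0$ and $L_1$ so that they meet $\supp\mu$, if they do not already, and apply Proposition \ref{p:baire}(a). For each $k$ we get $n_k\ge k$ and $p_k\ge e^{(h-1/k)n_k}$ chords of length $n_k$ that are $e^{n_k/k}$-regular. Put
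\begin{equation}\label{e:epsk}
\epsilon_k=c\,e^{-8n_k/k},
\end{equation}
with $c>0$ small and independent of $k$.

Proposition \ref{p:persist} and the conjugation invariance of Hofer's norm give $N_{\epsilon_k}(\varphi^{n_k}L_0,L_1)\ge p_k$. For each $\eta>0$ we have $\epsilon_k>e^{-\eta n_k}$ for large $k$. Hence $\mathrm H\ge h$.

In the monotone case, perturb $L_0$ very slightly to make it transverse to $\varphi^{-n_k}L_1$. Strips of width $n_k$, for a generic perturbation of $J_t$, compute the barcode of this pair. By Lemma \ref{l:energy} the $p_k$ chords are $\epsilon_k$-isolated. So (B2) and (B1) give $b_{\epsilon_k/2}(\varphi^{n_k}L_0,L_1)\ge p_k/2$, and $\hat\hbar\ge h$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:twist}]
Apply Theorem \ref{t:symp} to $\mathrm{id}\times\varphi$ on $\overline M\times M$, which has the same entropy as $\varphi$. The pair $(\graph g,\Delta)$ gives the upper bound.

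For $z\in\supp\mu$, the measure $\delta_z\times\mu$ is ergodic, has maximal entropy, and its support meets $\Delta$. So equality is attained by two small Hamiltonian perturbations of $\Delta$. These are graphs of Hamiltonian diffeomorphisms $g_0,g_1$ close to the identity. The symplectomorphism $g_1\times\mathrm{id}$ takes the pair $(\graph(\varphi^ng_0),\graph g_1)$ to $(\graph(\varphi^ng_0g_1^{-1}),\Delta)$. Take $g=g_0g_1^{-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rigid}]
Suppose that $h>0$. Let $\cL$ be a compact family of Lagrangian tori such that every Lagrangian plane in $TM$ is tangent to a member. A finite union of the local families from the proof of Proposition \ref{p:baire}(a) will do. By Lemma \ref{l:complete}, $\cL_0=\cL_1=\cL$ are ample on $(M,M)$.

Let $\eta>0$. By Theorem \ref{t:main} and Proposition \ref{p:persist}, for every large $n$ there are $L_0,L_1\in\cL$ with
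\[
N_{2\epsilon}(\varphi^nL_0,L_1)\ge e^{(h-\eta)n},\qquad\epsilon=e^{-\eta n}.
\]
If $\|\varphi^n\|<\epsilon$, the left-hand side is at most $N_\epsilon(L_0,L_1)$. This is at most $Ce^{m\eta n}$ by \eqref{e:upper}, whose constant is uniform over $\cL$. For $\eta<\min\{\gamma,h/(m+1)\}$ we get a contradiction.
\end{proof}

\subsection{Reeb flows}
\begin{proof}[Proof of Theorem \ref{t:reeb}]
Contact isotopies act transitively on pairs of distinct points. So we may assume that $\Lambda_0$ and $\Lambda_1$ meet $\supp\mu$. Apply Proposition \ref{p:baire}(b), and let $L_0,L_1$ be the resulting cones. Let $n=n_k$, $p_k$ and $\epsilon_k$ be as in \eqref{e:epsk}. Fix a profile $\zeta$ with maximal slope $a>1$, and let $X_0=[1/4,4]\times Y$. By Remark \ref{r:profile}, we may use this profile for large $k$.

Let $\beta=f\alpha$ satisfy $d_{C^0}(\alpha,\beta)<\epsilon$, and let its chords of length at most $an+1$ be non-degenerate. After multiplying $\beta$ by a constant very close to $1$, we may assume that none has length $an$.

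Put $K=\zeta(r/f)$. Its Hamiltonian vector field is $\zeta'(r/f)$ times the Reeb field of $\beta$. The function $\zeta'$ takes each value in $(0,a)$ exactly twice, with $\zeta''\ne0$ there. Hence $\varphi_K^nL_0$ is transverse to $L_1$, and there are exactly two intersection points for each chord of $\beta$ of length less than $an$.

We have $\varphi_K^n=\varphi^n\circ g$, where $g$ is generated by $F_t=(K-H)\circ\varphi_H^t$, $0\le t\le n$. For small $\epsilon$ this Hamiltonian is supported in the interior of $X_0$, and $\int\max|F_t|\,dt\le Cn\epsilon$. So Proposition \ref{p:persist} gives
\[
N_\epsilon(an_k+1)\ge p_k/2\qquad\text{whenever }Cn_k\epsilon<\epsilon_k.
\]
For each $\eta>0$, the threshold $\epsilon=e^{-\eta(an_k+1)}$ satisfies this condition for large $k$. Therefore $\mathrm H\ge h/a$. The Legendrians do not depend on $a$, so we can let $a\to1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:wrapped} and \ref{t:geod}]
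For Theorem \ref{t:wrapped}, let $L_0,L_1$ be any fillings of the Legendrians just constructed, and put $s_k=t_k=0$. For Theorem \ref{t:geod}, let $L_0,L_1$ be the fibres from Proposition \ref{p:baire}(c), and let $s_k,t_k$ be the corresponding times. In both cases the pair $(\varphi_H^{s_k}L_0,\varphi_H^{t_k}L_1)$ has $p_k$ chords of length $n_k$ that are $e^{n_k/k}$-regular. These pairs lie in a compact family.

Put $T_k=n_k+s_k-t_k$. Choose a profile $\zeta$ whose maximal slope $a>1$ is such that no $aT_k$ is the length of a Reeb chord. Almost every $a$ will do, by Sard's theorem. Extend $H$ by zero to $X=\widehat W$, and let $X_0=\widehat W\setminus\{r>4\}$. Let $\tilde\zeta$ agree with $\zeta$ for $r\le2$ and have slope $a$ for $r\ge2$.

Consider the filtered Floer complex of $(L_0,L_1;\psi)$ with $\psi=T_k\tilde\zeta$. By naturality, it is computed by the strips of Section \ref{s:strips} for the pair $(\varphi_H^{s_k}L_0,\varphi_H^{t_k}L_1)$, with $H$ replaced by $\tilde\zeta(r)$. Here we take $J_t=(\varphi^t_{\tilde\zeta})^*J$, with $J$ of contact type for $r\ge2$. As before, we achieve transversality by perturbations in $\{r<2\}$ that change the barcode arbitrarily little.

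By the maximum principle these strips lie in the region $r\le2$, where $\tilde\zeta=\zeta$. So Lemma \ref{l:energy} applies to them, and $p_k$ generators of the complex are $\epsilon_k$-isolated, with $\epsilon_k$ as in \eqref{e:epsk}.

These generators correspond to Reeb chords of length $T_k(1+O(1/k))$. For large $k$ this length lies in $[\tau_0+1,aT_k-1]$. Lemma \ref{l:window} and (W2) now give $p_k/2$ bars of $HW$ that are longer than $\epsilon_k/7$ and begin before $aT_k$. That is,
\[
b_{\epsilon_k/7}(aT_k)\ge p_k/2.
\]
Hence $\hat\hbar(\alpha;L_0,L_1)\ge h/a$. Letting $a\to1$ proves Theorem \ref{t:wrapped}, and together with (W3) it proves Theorem \ref{t:geod}.
\end{proof}

\end{document}
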